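\documentclass[11pt]{amsart}
\usepackage{palatino, mathpazo}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Xb}{\bar{X}}
\newcommand{\Yh}{\hat{Y}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\vdim}{\operatorname{vdim}}
\newcommand{\vir}{\operatorname{vir}}
\newcommand{\pt}{\operatorname{pt}}

\title[GW theory under an arbitrary extremal transition]
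{Gromov--Witten theory of threefolds\\ under an arbitrary extremal transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the change of Gromov--Witten theory, in all genera, under every
extremal transition of projective Calabi--Yau threefolds. Nothing is assumed
about the singularities. The partition function of the smoothing is a linear
transform of that of the crepant resolution, and the coefficients depend only on
a formal neighborhood of the singular locus. The same formula holds, with
descendents, for all transitions of threefolds through isolated singularities.
We also prove quantum naturality for all small transitions of Calabi--Yau
fourfolds.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\subsection{Statement of the main results}

An \emph{extremal transition} $Y \searrow X$ consists of a normal Gorenstein
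projective variety $\Xb$, a projective crepant resolution $\pi: Y \to \Xb$, and a
flat projective family $\cX \to \Delta$ over a pointed smooth curve, with special
fiber $\Xb$ and smooth general fiber $X$. We work over $\mathbb{C}$.

Flops and extremal transitions are the two surgeries by which one hopes to connect
Calabi--Yau threefolds \cite{Re, Mo}, and Ruan \cite{Ru} asked how Gromov--Witten
theory behaves under each of them. For threefold flops the answer is in \cite{LR}.
For simple flops of any dimension it is in \cite{LLW} in genus zero and in
\cite{ILLW} in all genera. For transitions, Li and Ruan \cite{LR} gave the answer
when $\dim Y = 3$ and $\pi$ is small: add up the invariants of $Y$ over all
classes with the same image in $\Xb$. This rule fails when $\pi$ contracts a
divisor. We find the rule which replaces it.

Let $S$ be the singular locus of $\Xb$ and let $E_1, \ldots, E_r$ be the
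exceptional divisors of $\pi$. They may be singular, and they may meet in any
way. For a curve class $\beta$ on $Y$ put
\[
 m(\beta) = (E_1.\beta, \ldots, E_r.\beta) \in \mathbb{Z}^r .
\]
For threefolds we make one assumption:
\begin{equation} \label{e:K}
 K_{\Xb}.C = 0 \quad \text{for every curve } C \subset S .
\end{equation}
It holds for \emph{every} Calabi--Yau transition, and for \emph{every} transition
with isolated singularities.

An insertion $\tau_a \gamma$ is \emph{admissible} if $\gamma \in H^*(\Xb, \Q)$
and $\gamma|_S = 0$. It defines an insertion on $Y$ by pull-back and on $X$ by
specialization. If $S$ is finite, all classes of positive degree are allowed. For
Calabi--Yau threefolds no insertion is needed. Given a list $\tau$ of admissible
insertions, $Z^Y(\tau) = \sum_\beta Z^Y_\beta(\tau) q^\beta$ denotes the
all-genus partition function, with $Z^Y_\beta(\tau) \in \Q(\!(u)\!)$; see
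Section~\ref{s:1}. In $Z^X(\tau)$ we record curve classes by their images in
$H_2(\Xb, \Q)$, unless we say otherwise.

We call a series \emph{local} if it is computed from the formal completions of
$\cX \to \Delta$ along $S$ and of $\pi$ along $\pi^{-1}(S)$. Thus the same local
series serves for all transitions with isomorphic completions.

\begin{theorem} \label{t:main}
Let $Y \searrow X$ be an extremal transition of threefolds satisfying
\eqref{e:K}. There are local series $\sW_m(u, q)$ and $\sV_m(u, q)$, indexed by
$m \in \N^r$, with the following properties.
\begin{enumerate}
\item[(i)] $\sW_m = 1 + \sum_{\delta \ne 0} \sW_{m, \delta}(u)\, q^\delta$, where
$\delta$ runs over classes of curves in $\pi^{-1}(S)$.
\item[(ii)] For each admissible list $\tau$ there is a unique family
$R_\beta(\tau) \in \Q(\!(u)\!)$, indexed by the effective classes $\beta$ on $Y$
with $m(\beta) \in \N^r$, such that
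\begin{equation} \label{e:Y}
 Z^Y(\tau) = \sum_\beta R_\beta(\tau)\, q^{\beta}\, \sW_{m(\beta)} .
\end{equation}
In each degree on $\Xb$, only finitely many $R_\beta(\tau)$ are nonzero.
\item[(iii)] With the same coefficients,
\begin{equation} \label{e:X}
 Z^X(\tau) = \sum_\beta R_\beta(\tau)\, q^{\pi_* \beta}\, \sV_{m(\beta)} .
\end{equation}
\end{enumerate}
\end{theorem}

The series $\sW_m$ and $\sV_m$ do not depend on $\tau$. They are defined in
Section~\ref{s:3}. By (i), equation \eqref{e:Y} can be solved for $R$:
\begin{equation} \label{e:inverse}
 R_\beta(\tau) = \sum_{k \ge 0} (-1)^k
 \sum_{\beta_0 < \cdots < \beta_k = \beta} Z^Y_{\beta_0}(\tau)
 \prod_{j = 1}^k \sW_{m(\beta_{j - 1}),\, \beta_j - \beta_{j - 1}} .
\end{equation}
Here all $\beta_j$ are effective with $m(\beta_j) \in \N^r$, and $\beta' <
\beta''$ means that $\beta'' - \beta'$ is effective and nonzero. The sum is
finite. Formulas \eqref{e:X} and \eqref{e:inverse} together compute $Z^X$ from
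$Z^Y$. A refinement separates the curve classes of $X$ which become homologous in
$\Xb$.

\begin{corollary} \label{c:CY}
Let $Y \searrow X$ be any extremal transition of projective threefolds with
trivial canonical class and $h^{2, 0}(X) = 0$. For each $\beta' \in H_2(X, \Q)$,
the series $Z^X_{\beta'}$ is a finite linear combination of the series
$Z^Y_\beta$ with $E_i.\beta \ge 0$ for all $i$. The coefficients are polynomials
in the coefficients of local series. Hence the Gromov--Witten invariants of $Y$
and the local data determine those of $X$, in every genus and every curve class.
\end{corollary}

For isolated singularities the answer often has exactly the shape of the
Li--Ruan rule, with weights. Put
\[
 \tilde Z^Y(\tau) = Z^Y(\tau) \Big/ \sum_{\pi_* \beta = 0}
 Z^Y_\beta(\emptyset)\, q^\beta .
\]

\begin{theorem} \label{t:weights}
Let $Y \searrow X$ be an extremal transition of threefolds with $S$ finite.
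Assume that some divisor supported on $\bigcup E_i$ is $\pi$-ample, as is the
case when $\Xb$ is $\Q$-factorial. There are local weights $\kappa(m) \in
\Q(\!(u)\!)$, with $\kappa(0) = 1$ and $\kappa(m) = 0$ for $m \notin \N^r$, such
that
\[
 Z^X_b(\tau) = \sum_{\pi_* \beta = b} \kappa(E_1.\beta, \ldots, E_r.\beta)\,
 \tilde Z^Y_\beta(\tau)
\]
for all $b \in H_2(\Xb, \Q)$ and all admissible $\tau$. The sum is finite.
\end{theorem}

Part of the argument works in every dimension.

\begin{theorem} \label{t:higher}
Let $Y \searrow X$ be an extremal transition of dimension $n \ge 3$, with $\pi$
small and $K_{\Xb}$ numerically trivial. Let $0 \ne b \in H_2(\Xb, \Q)$.
\begin{enumerate}
\item[(i)] For every $\gamma \in H^{2n - 4}(\Xb, \Q)$,
\[
 \sum_{\beta' \mapsto b} \langle \gamma \rangle^X_{0, \beta'}
 = \sum_{\pi_* \beta = b} \langle \gamma \rangle^Y_{0, \beta},
\]
and only finitely many terms are nonzero.
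\item[(ii)] If $n = 4$ and $H^1(\Xb, \Q) = 0$, the same identity holds for all
genus zero primary invariants with insertions from $H^*(\Xb, \Q)$. Consequently
the three-point functions of $X$ and $Y$ agree on $H^*(\Xb, \Q)$ once the
exceptional Novikov variables are set to $1$.
\end{enumerate}
\end{theorem}

Part (ii) is Ruan's quantum naturality \cite{Ru}, in the form of an identity of
three-point functions, for small transitions of Calabi--Yau fourfolds.

\subsection{Outline of the contents}

Section~\ref{s:1} fixes notation and recalls the logarithmic degeneration
formula. In Section~\ref{s:2} we build semistable degenerations of $X$ and of $Y$
whose special fibers share one component, a log resolution $\Yh$ of $\Xb$. The
other components lie over $S$, and we know almost nothing about them. In
Section~\ref{s:3} they are packaged into $\sV_m$ and $\sW_m$.

The main theorems are proved in Section~\ref{s:4}. A contact point of a curve
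with the boundary of $\Yh$ defines a valuation, and it lowers the virtual
dimension by the discrepancy of that valuation. Since $\Xb$ is canonical, no
contact point raises the dimension. In dimension three there is nothing to spare.
So only transverse contacts with the crepant divisors survive, and the two parts
of the curve are glued at general points. This is why no classification of the
singularities is required.

Section~\ref{s:5} makes the series explicit for del Pezzo contractions and checks
the formula on the quintic.

\subsection{Some remarks on earlier work and on analytic continuation}

Degenerating both sides of a surgery so that they share a component is the method
of \cite{LR}. It was carried out algebraically in \cite{LY}, and it underlies
\cite{LLW, ILLW, LLW2, LWW}. In those works the common component has a smooth
boundary and the local models are explicit. Triangular inversion of a
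degeneration formula goes back to \cite{MP, HLR}. That discrepancies control
expected dimensions is also a familiar principle; see \cite{Mc}. Expansions of
the shape \eqref{e:Y} appear in physics, where $\sW_m$ plays the role of a Wilson
loop expectation value \cite{HLW, HKKW}.

Our main tool is the degeneration formula of \cite{ACGS, Ra, MR}. By itself it
expresses $Z^X$ through logarithmic invariants of $\Yh$ with arbitrary tangencies
and with insertions coupling different contact points. What we add is the pair of
compatible degenerations for an arbitrary transition, the collapse of the formula
to \eqref{e:Y} and \eqref{e:X}, and the resulting expression in terms of ordinary
invariants of $Y$.

Beyond small transitions of threefolds, the comparisons that we know concern
genus zero and particular geometries: toric degenerations of some flag varieties
\cite{IX}, toric hypersurfaces and blow-ups \cite{Mi, MS}, and del Pezzo
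contractions \cite{LWW}. Following \cite{Mo}, those papers reach $X$ as a limit
of an analytic continuation of the theory of $Y$. We do \emph{not} prove such a
statement. Our comparison is algebraic and finite in each degree, and it does not
locate a transition point in the K\"ahler moduli space. In dimension at least
five we obtain only Theorem~\ref{t:higher}(i).

\section{Partition functions and the degeneration formula} \label{s:1}

\subsection{The partition function}

Homology and cohomology have rational coefficients. Let $M$ be a smooth
projective threefold and $\tau = (\tau_{a_1} \gamma_1, \ldots, \tau_{a_k}
\gamma_k)$. Put
\[
 Z^M_\beta(\tau) = \sum_{g \in \mathbb{Z}}
 \langle \tau \rangle^{\bullet M}_{g, \beta}\, u^{2g - 2} .
\]
The domain $C$ may be disconnected, $1 - g = \chi(\cO_C)$, and no connected
component is contracted. We set $Z^M_0(\emptyset) = 1$. Odd insertions obey the
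usual sign rule. Put
\[
 d(\tau) = \sum_j \big(a_j + \tfrac12 \deg \gamma_j - 1\big).
\]
Then $Z^M_\beta(\tau) = 0$ unless $c_1(M).\beta = d(\tau)$.

\subsection{Review of the logarithmic degeneration formula}

Let $\cW \to \Delta$ be a projective semistable degeneration, of any relative
dimension $n$. Thus $\cW$ is smooth and the special fiber $W_0$ is a reduced
simple normal crossings divisor. Let $P$ be the dual complex of $W_0$.

A rational point $p \in P$ determines a pair $(W_p, \partial W_p)$ of dimension
$n$, up to toroidal modification. If $p$ is a vertex, $W_p$ is the corresponding
component and $\partial W_p$ is its intersection with the other components. In
general $W_p$ is a compactified torus bundle over the stratum whose cell contains
$p$ in its interior. Logarithmic Gromov--Witten invariants \cite{GS} are not
changed by toroidal modifications \cite{AW}.

A \emph{rigid graph} $\Gamma$ is a rigid decorated tropical map to $P$ in the
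sense of \cite{ACGS}. Each vertex $v$ has a position $p_v \in P$, a genus $g_v$,
a curve class $\beta_v$ on $W_v := W_{p_v}$, and some of the markings. Each edge
$e$ lies in one cell and has an integral slope, of divisibility $w_e$. The slopes
at $v$ are contact orders of $\beta_v$ with $\partial W_v$. Rigidity means that
the positions and edge lengths cannot be varied within the combinatorial type. In
particular no edge is contracted.

An edge $e$ determines an irreducible boundary divisor $D_e$, shared by the pairs
at its two ends. Let $M_v$ be the space of connected logarithmic stable maps to
$(W_v, \partial W_v)$ with the data of $v$. It has an evaluation map to
$\prod_{e \ni v} D_e$. Cap $[M_v]^{\vir}$ with the insertions carried by $v$ and
push forward. On a sufficiently fine toroidal modification, Poincar\'e duality
gives a class
\[
 \eta_v \in H^*_{\log}\Big(\prod\nolimits_{e \ni v} D_e\Big),
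\]
where $H^*_{\log}$ is the direct limit of cohomology over smooth toroidal
modifications.

\begin{theorem}[\cite{ACGS, Ra, MR}] \label{t:deg}
Let $W$ be the general fiber, let the insertions come from $H^*(W_0)$, and let $b
\in H_2(W_0)$. Then
\[
 \sum_{\beta \mapsto b} \langle \tau \rangle^W_{g, \beta}
 = \sum_\Gamma \frac{\prod_e w_e}{|\Aut \Gamma|}
 \int_{\prod_e D_e} \prod_v \eta_v .
\]
The sum is over the connected rigid graphs of total genus $g$ and total class
$b$, and it is finite.
\end{theorem}

The decomposition into rigid graphs is \cite{ACGS}, the gluing of virtual classes
is \cite[Theorem~B]{Ra}, and the numerical form is the Gromov--Witten case of
\cite[Theorem~B and Part~2]{MR}. There the integral is expanded by the K\"unneth
decomposition of the strict transform of the diagonal. We have restricted to that
strict transform instead. Taking products gives the same formula for disconnected
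invariants, with disconnected graphs.

We use three immediate properties of $\eta_v$. Let $\epsilon_v$ be $\vdim M_v$
minus the complex degree of the insertions at $v$.
\begin{enumerate}
\item[(a)] If $\epsilon_v < 0$, then $\eta_v = 0$.
\item[(b)] If $\epsilon_v = 0$, then $\eta_v = N_v [\pt]$, where $N_v \in \Q$ is
the logarithmic invariant of $v$ with no condition at the contact points. This
holds because every modification of $\prod_{e \ni v} D_e$ is connected.
\item[(c)] The class $\eta_v$ is supported on the image of $M_v$.
\end{enumerate}

\section{Semistable models} \label{s:2}

In this section the dimension $n$ is arbitrary. Put $U = \Xb \setminus S$. The
map $\pi$ is an isomorphism over $U$, since a smooth variety has no nontrivial
crepant resolution. We shrink $\Delta$ freely.

\subsection{Two degenerations with a common component}

\begin{proposition} \label{p:models}
After base changes of $\Delta$, there are projective semistable degenerations
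$\cW^X$ and $\cW^Y$, with birational morphisms
\[
 \cW^X \to \cX, \qquad \cW^Y \to Y \times \Delta,
\]
which are isomorphisms outside the parts of the special fibers lying over $S$.
Call the component which meets $U$ the \emph{main} component. Then:
\begin{enumerate}
\item[(i)] In each special fiber, the preimage of $S$ is the union of the
non-main components.
\item[(ii)] The main component $(\Yh, D)$ of $\cW^X$ has a birational morphism
$\rho: \Yh \to Y$ over $\Xb$. The main component of $\cW^Y$ is a toroidal
modification of $(\Yh, D)$.
\item[(iii)] Near a general point of $E_i$, the special fiber of $\cW^Y$ is $Y$
with a chain of $\PP^1$-bundles over $E_i$ attached along $E_i$.
\item[(iv)] Each model has an effective divisor $B$, supported on the non-main
components, such that $-B$ is ample over $\cX$, respectively over $Y \times
\Delta$.
\end{enumerate}
The non-main parts of the two models are local.
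\end{proposition}

\begin{proof}
Let $t$ be a parameter on $\Delta$. By \cite{RG} there is an ideal $J \subset
\cO_{\Xb}$, with cosupport exactly $S$, such that $\Bl_J \Xb$ dominates $Y$. Blow
up the preimage of $J$ in $\cO_{\cX}$. The strict transform of $\Xb$ is $\Bl_J
\Xb$, and the preimage of $S$ is a Cartier divisor. Resolve, so that the total
space is smooth and the special fiber has simple normal crossings support. This
can be done without changing the locus where these conditions already hold
\cite{Sz}. Finally make a base change, normalize, and perform a projective
toroidal subdivision, as in \cite{KKMS}. This gives $\cW^X$. Its main component
dominates $Y$, and $D = \Yh \setminus U$.

Since $Y$ is smooth, there is an effective $\rho$-exceptional divisor $G_0$ with
$-G_0$ ample over $Y$. Its support is the whole exceptional locus of $\rho$.
After replacing $G_0$ by a multiple, $\Yh$ is the blow-up of $I_0 = \rho_*
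\cO(-G_0)$, and $I_0 \cO_{\Yh} = \cO(-G_0)$. Put
\[
 I = I_0 \cdot \cO_Y(-E_1 - \cdots - E_r).
\]
Then $\Bl_I Y = \Yh$, and $I \cO_{\Yh}$ defines a divisor with support exactly
$D$.

Blow up $(I, t)$ in $Y \times \Delta$. The strict transform of $Y \times 0$ is
covered by the charts attached to local sections $f$ of $I$. Such a chart is
given by the ring
\[
 \cO_Y[I/f][s], \qquad t = sf,
\]
in which $s$ is a free variable. So the strict transform is $\{s = 0\} = \Yh$.
Near it the total space is smooth, the special fiber has simple normal crossings
support, and the other components cut out $D$. Near a general point of $E_i$ we
have $I = \cO(-E_i)$, so there the blow-up is the degeneration to the normal cone
of a smooth divisor.

Now resolve without changing these two open sets, and apply \cite{KKMS} again.
The last step changes $(\Yh, D)$ by a toroidal modification, and it replaces the
$\PP^1$-bundle over a general point of $E_i$ by a chain. This gives $\cW^Y$ and
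proves (i)--(iii).

Each model is obtained by finite maps and by blow-ups centered in the special
fiber. So it has a relatively ample divisor $-B$ supported on that fiber. Adding
a multiple of the whole fiber removes the main component from $B$. Then $B$ is
exceptional, hence effective by the negativity lemma \cite[Lemma~3.39]{KM}. This
proves (iv).

Every ideal that we blew up can be taken to be cosupported over $S \times 0$.
Such ideals, and normalization, can be transported along an isomorphism of formal
completions. This proves the last assertion.
\end{proof}

From now on we fix any pair of models satisfying (i)--(iv).

\subsection{Contact orders and discrepancies}

Write $D = \sum_j D_j$. Each $D_j$ is either the strict transform $\hat E_i$ of
some $E_i$, or is $\rho$-exceptional. Since $\pi$ is crepant and $Y$ is smooth,
\begin{equation} \label{e:disc}
 K_{\Yh} + D = (\pi \rho)^* K_{\Xb} + \sum_j A_j D_j ,
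\end{equation}
where $A_j = 1$ for the $\hat E_i$, and $A_j \ge 2$ for all other components.

A nonzero contact order $c$ with $(\Yh, D)$ has coordinates $c_j \in \N$. Put
$A(c) = \sum_j A_j c_j$. Then $A(c) \ge 1$. Equality holds exactly when $c$ is a
transverse contact with one $\hat E_i$ and with no other component. We call such
a contact order \emph{crepant}.

Let $L$ be a relatively ample divisor on $\cX$.

\begin{lemma} \label{l:bounded}
Let $\hat \beta \ne 0$ be an effective class on $\Yh$ with $D_j.\hat \beta \ge 0$
for all $j$. Then $L.\hat \beta > 0$. There are only finitely many such classes
of bounded $L$-degree.
\end{lemma}

\begin{proof}
For large $k$ the divisor $kL - B$ is ample on $\Yh$, and $B|_{\Yh}$ is effective
and supported on $D$. Hence $0 < (kL - B).\hat \beta \le k\, L.\hat \beta$.
\end{proof}

The space $H^2(\Yh)$ is the direct sum of $\rho^* H^2(Y)$ and the span of the
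$\rho$-exceptional divisors. So a class $\hat \beta$ orthogonal to these divisors
equals $\rho^! \beta$, where $\beta = \rho_* \hat \beta$, and then
\begin{equation} \label{e:charge}
 \hat E_i.\hat \beta = E_i.\beta .
\end{equation}
This applies to every class whose contact orders are all crepant.

\section{The local series} \label{s:3}

In this section $n = 3$.

\subsection{Definition}

Let $\cW$ be either model, and let $p_0 \in P$ be the vertex of the main
component. The \emph{degree} of a curve class is its degree on $L$ if $\cW =
\cW^X$, and on a fixed ample divisor of $Y$ if $\cW = \cW^Y$.

A \emph{local graph of charge} $m \in \N^r$ is a possibly disconnected decorated
tropical map $\Lambda$ to $P$ with the following properties.
\begin{enumerate}
\item It has no markings and no vertex at $p_0$.
\item For each $i$ it has $m_i$ labeled legs which end at $p_0$. Seen from $p_0$,
they have the crepant contact order of $\hat E_i$.
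\item It is rigid when the ends of the legs are held at $p_0$.
\item Every connected component without legs has positive degree.
\end{enumerate}
Let $e(\Lambda)$ be the number of edges, legs included. Let $b(\Lambda)$ be the
sum of the classes $\beta_v$, and put $h(\Lambda) = \sum_v (2g_v - 2) +
2e(\Lambda)$. For a leg $\ell$ the divisor $D_\ell$ is one of the $\hat E_i$.
Define
\begin{equation} \label{e:cap}
 \sC_m = \sum_\Lambda \frac{\prod_e w_e}{|\Aut \Lambda|}\,
 u^{h(\Lambda)} q^{b(\Lambda)}
 \int_{\prod_e D_e} \prod_v \eta_v \prod_{\ell} [\pt \in D_\ell],
\end{equation}
where automorphisms fix the legs. Only strata lying over $S$ enter this formula.
So $\sC_m$ is local.

For $\cW^Y$ we push the classes to $H_2(Y)$ and call the result $\sW_m$. For
$\cW^X$ we push them to $H_2(\Xb)$ and call the result $\sV_m$.

\begin{lemma} \label{l:finite}
In bounded degree, $\sC_m$ involves finitely many curve classes, and its
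coefficients are Laurent series in $u$.
\end{lemma}

\begin{proof}
This is the usual finiteness argument for tropical types, as in \cite{GS}. We
need only consider graphs for which all $M_v$ are nonempty. A component $F$ of
$W_0$ defines a piecewise affine function $x_F$ on $P$, and the outgoing slopes
of $x_F$ at $v$ add up to $F.\beta_v$. Summing over $v$ shows that
$F.b(\Lambda)$ is determined by $m$.

By Proposition~\ref{p:models}(iv), $b(\Lambda)$ therefore has bounded degree on
an ample divisor of $\cW$. This bounds the images of the $\beta_v$ in $\cW$, and
the number of nonzero ones. It also bounds all slopes: the total slope of $x_F$
across a level set is at most $\sum_v |F.\beta_v|$ plus the contribution of the
legs.

By (4) the number of connected components is bounded, so $h(\Lambda)$ is bounded
below. If $h(\Lambda)$ is bounded above, the genus is bounded, and stability
bounds the number of the remaining vertices. Finally, a rigid graph is determined
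by its type.
\end{proof}

\subsection{The leading term}

\begin{proposition} \label{p:unit}
The coefficient of $q^0$ in $\sW_m$ is $1$.
\end{proposition}

\begin{proof}
Let $\Lambda$ contribute to this coefficient. The images in $Y$ of the classes
$\beta_v$ are effective and add up to zero, so they all vanish. Thus each curve
in $M_v$ maps to a single point of $Y$, and by (4) every connected component of
$\Lambda$ has a leg.

Represent the point classes in \eqref{e:cap} by general points, with distinct
images $y_\ell \in Y$. By (c), the integrand is supported where all the edges of
a connected component evaluate to the same point of $Y$. Hence the integral
vanishes unless every component has exactly one leg. It is then a product over
the components.

Consider one component, with $y = y_\ell \in E_i$. Again by (c), the image in $Y$
of each of its $W_v$ and $D_e$ must contain $y$. By
Proposition~\ref{p:models}(iii), the component lies on the segment of $P$ formed
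by the chain over $E_i$, and each $\beta_v$ is a multiple of the fiber class.

At an interior point of the segment, the total weight of the edges on the two
sides of a vertex is the same. The leg has weight one. So the component is a path
of weight one from $p_0$ to the far end of the segment. By rigidity it has one
vertex on each member of the chain, and no others.

Over $y$, the space $M_v$ parametrizes genus $g_v$ maps of degree one to $\PP^1$,
relative to one or two points. Its virtual class is that of the maps to $\PP^1$,
capped with
\[
 e(\mathbb{E}^\vee \otimes T_y E_i) = \lambda_{g_v}^2 ,
\]
where $\mathbb{E}$ is the Hodge bundle. By Mumford's relation this vanishes for
$g_v > 0$. For $g_v = 0$ the space over $y$ is one reduced point.

So exactly one graph contributes. It is a union of paths with all genera zero. It
has no automorphisms, $h(\Lambda) = 0$, and the integral is $1$.
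\end{proof}

\section{Degeneration analysis} \label{s:4}

\subsection{The dimension of a main vertex}

Let $\Gamma$ be a rigid graph for either model. Call a vertex \emph{main} if it
lies at $p_0$. No edge joins two main vertices, since it would be contracted.

\begin{lemma} \label{l:dim}
Let $n$ be arbitrary and let $\tau$ be admissible.
\begin{enumerate}
\item[(i)] If a non-main vertex carries a marking, then $\Gamma$ contributes
zero.
\item[(ii)] If $v$ is main, with insertions $\tau_v$ and contact orders $c_e$,
then
\[
 \epsilon_v = (n - 3)(1 - g_v) + c_1(\Xb).\beta_v - d(\tau_v)
 - \sum_{e \ni v} \big(A(c_e) - 1\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is not main, $W_v$ maps to $S$, where the inserted classes vanish. This
proves (i). If $v$ is main and has $k_v$ markings, then
\[
 \vdim M_v = (n - 3)(1 - g_v) - (K_{\Yh} + D).\beta_v + k_v + \#\{e \ni v\}.
\]
Now use \eqref{e:disc} and $D_j.\beta_v = \sum_{e \ni v} c_{e, j}$.
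\end{proof}

\begin{proposition}[Only crepant contacts survive] \label{p:crepant}
Let $n = 3$ and assume \eqref{e:K}. Let $\Gamma$ be a possibly disconnected rigid
graph whose total class $b$ satisfies $c_1(\Xb).b = d(\tau)$. If $\Gamma$
contributes, then every main vertex has $\epsilon_v = 0$, and all its contact
orders are crepant.
\end{proposition}

\begin{proof}
By \eqref{e:K}, the classes of the non-main vertices have degree zero on
$K_{\Xb}$. By Lemma~\ref{l:dim}(i), all markings are on main vertices. Hence
\[
 \sum_{v \text{ main}} \big(c_1(\Xb).\beta_v - d(\tau_v)\big) = 0 .
\]
Lemma~\ref{l:dim}(ii) now gives
\[
 \sum_{v \text{ main}} \epsilon_v
 = - \sum_{v \text{ main}} \sum_{e \ni v} \big(A(c_e) - 1\big) \le 0 .
\]
By (a), each $\epsilon_v$ is nonnegative. So every term on both sides is zero.
\end{proof}

\subsection{Factorization}

Let $n = 3$. Let $\beta$ be a class on $Y$ with $m = m(\beta) \in \N^r$. A
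\emph{main graph} $\Gamma_0$ of class $\beta$ is a finite set of main vertices,
with genera and nonzero classes adding up to $\rho^! \beta$. The markings, and
$m_i$ labeled crepant contacts with each $\hat E_i$, are distributed among these
vertices, and there are no other contacts. Define
\begin{equation} \label{e:R}
 R_\beta(\tau) = \frac{1}{m_1! \cdots m_r!} \sum_{\Gamma_0}
 \frac{1}{|\Aut \Gamma_0|} \prod_v N_v\, u^{2g_v - 2},
\end{equation}
where $N_v = 0$ unless $\epsilon_v = 0$. This is the disconnected logarithmic
series of $(\Yh, D)$ with crepant contacts only. By
Proposition~\ref{p:models}(ii) and \cite{AW}, it is the same for the two models.
By Lemma~\ref{l:bounded} it is a Laurent series in $u$, and in each $L$-degree it
vanishes for all but finitely many $\beta$.

Let $\iota(\beta)$ be the image of $\rho^! \beta$ in $H_2(W_0)$.

\begin{proposition} \label{p:factor}
Assume \eqref{e:K}. For either model, with general fiber $W$ and with classes
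recorded in $H_2(W_0)$,
\[
 Z^W(\tau) = \sum_\beta R_\beta(\tau)\, q^{\iota(\beta)}\, \sC_{m(\beta)} .
\]
\end{proposition}

\begin{proof}
The family $\cX \to \Delta$ is Gorenstein and $\pi$ is crepant. So in both cases
$c_1(W)$ is the pull-back of $c_1(\Xb)$. If $c_1(\Xb).b \ne d(\tau)$, the
coefficient of $q^b$ vanishes on both sides. Otherwise we apply
Theorem~\ref{t:deg}, summing over the graphs with no connected component of
degree zero. By Proposition~\ref{p:crepant} we may assume that all edges at main
vertices are crepant and that $\epsilon_v = 0$ there.

Label these edges and cut them. A main vertex of class zero has no edges, so it
would be a component of degree zero and does not occur. Thus the main vertices
form a main graph $\Gamma_0$ of some class $\beta$. By \eqref{e:charge} it has
$E_i.\beta$ contacts with $\hat E_i$. The remainder is a local graph $\Lambda$ of
charge $m(\beta)$. Indeed the main vertices cannot move, so $\Gamma$ is rigid if
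and only if $\Lambda$ is.

Conversely, any $\Gamma_0$ and $\Lambda$ of the same charge glue to a rigid
graph. Each component containing a main vertex has positive degree, by
Lemma~\ref{l:bounded}. So the glued graph has no component of degree zero.

The groupoid of the graphs $\Gamma$ is therefore the quotient of the groupoid of
pairs $(\Gamma_0, \Lambda)$ by the relabeling group $\prod_i S_{m_i}$. This
accounts for the factorials in \eqref{e:R}. The cut edges have weight one, and
\[
 2g(\Gamma) - 2 = \sum_{v \text{ main}} (2g_v - 2) + h(\Lambda).
\]
Finally, by (b),
\[
 \prod_{v \text{ main}} \eta_v
 = \prod_{v \text{ main}} N_v \cdot \prod_\ell [\pt \in D_\ell].
\]
So the contribution of $\Gamma$ is the product of the terms of $\Gamma_0$ in
\eqref{e:R} and of $\Lambda$ in \eqref{e:cap}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t:main}]
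Part (i) is Proposition~\ref{p:unit}. Apply Proposition~\ref{p:factor} to $\cW^Y$
and push the classes to $Y$. This gives \eqref{e:Y}. Apply it to $\cW^X$ and push
the classes to $\Xb$. This gives \eqref{e:X}. The finiteness in (ii) was noted
after \eqref{e:R}.

For $m(\beta) \in \N^r$, the coefficient of $q^\beta$ in \eqref{e:Y} reads
\[
 R_\beta = Z^Y_\beta - \sum_{\beta' < \beta}
 R_{\beta'}\, \sW_{m(\beta'),\, \beta - \beta'} .
\]
Induction on an ample degree on $Y$ proves uniqueness, and also
\eqref{e:inverse}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:CY}]
Since $h^{2, 0}(X) = 0$, the monodromy of $\cW^X$ on $H^2(X)$ preserves a lattice
and a definite form, so it has finite order. It is unipotent because $\cW^X$ is
semistable. Hence it is trivial. By the local invariant cycle theorem, $H^2(W_0)
\to H^2(X)$ is surjective, so $H_2(X) \to H_2(W_0)$ is injective.

Thus $Z^X_{\beta'}$ is a single coefficient of the series in
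Proposition~\ref{p:factor}. It is a finite combination of the $R_\beta$, and we
substitute \eqref{e:inverse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weights}]
As $S$ is finite, all local graphs have class zero in $\Xb$. So $\sV_m \in
\Q(\!(u)\!)$ by Lemma~\ref{l:finite}, and $\sV_0 = 1$ by condition (4). Also
$\sW_m$ involves only classes contracted by $\pi$.

Take $\tau = \emptyset$ in \eqref{e:Y} and keep the contracted classes. By
Lemma~\ref{l:bounded}, only $R_0 = 1$ contributes. Hence the denominator in the
definition of $\tilde Z^Y$ is $\sW_0$. Put $\tilde \sW_m = \sW_m / \sW_0$. Its
constant term is $1$, and
\begin{equation} \label{e:tilde}
 \tilde Z^Y(\tau) = \sum_\beta R_\beta(\tau)\, q^\beta\, \tilde \sW_{m(\beta)} .
\end{equation}

Let $G = \sum g_i E_i$ with $-G$ ample over $\Xb$. All $g_i$ are positive, by the
negativity lemma. Set $\kappa = 0$ outside $\N^r$, and define $\kappa$ on $\N^r$
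by
\begin{equation} \label{e:kappa}
 \sum_\delta \tilde \sW_{m, \delta}\; \kappa\big(m + m(\delta)\big) = \sV_m .
\end{equation}
A nonzero contracted effective class $\delta$ has $G.\delta < 0$. A term of the
sum vanishes unless $-G.\delta \le \sum g_i m_i$. So the sum is finite, and
\eqref{e:kappa} determines $\kappa(m)$ by induction on $\sum g_i m_i$. In
particular $\kappa(0) = 1$.

The divisor $kL - G$ is ample on $Y$ for large $k$. So only finitely many
effective classes $\beta$ over $b$ have $m(\beta) \in \N^r$. By \eqref{e:tilde}
and \eqref{e:kappa},
\[
 \sum_{\pi_* \beta = b} \kappa(m(\beta))\, \tilde Z^Y_\beta(\tau)
 = \sum_{\pi_* \beta = b} R_\beta(\tau)\, \sV_{m(\beta)} .
\]
The right side is $Z^X_b(\tau)$ by \eqref{e:X}.
\end{proof}

\begin{remark}
If $\pi$ is small and $n = 3$, then $r = 0$ and $S$ is finite. Equation
\eqref{e:tilde} says that $\tilde Z^Y_\beta = R_\beta$, and \eqref{e:X} becomes
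the rule of \cite{LR}. No deformation to ordinary double points is used.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:higher}]
Since $r = 0$, we have $A(c) \ge 2$ for every nonzero contact order. The variety
$\Xb$ is terminal, so $\dim S \le n - 3$ by \cite[Corollary~5.18]{KM}. Hence
every class of degree greater than $2n - 6$ is admissible.

(i) Apply Theorem~\ref{t:deg} to either model. By Lemma~\ref{l:dim}, the marking
lies on a main vertex $v$, and
\[
 \epsilon_v = - \sum_{e \ni v} \big(A(c_e) - 1\big).
\]
This is negative if $v$ has an edge. So the connected graph $\Gamma$ is the
single vertex $v$. Both sides of the identity therefore equal the sum of the
logarithmic invariants of $(\Yh, D)$ with insertion $\gamma$ and no contacts,
taken over the classes above $b$. These classes are finite in number by
Lemma~\ref{l:bounded}. The same calculation, done class by class on $Y$, shows
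that only their images can have nonzero invariants.

(ii) The fundamental class and divisor axioms remove the insertions of degrees
$0$ and $2$, in the same way on both sides. By dimension there remain either one
insertion of degree $4$, or two of degree $3$. The first case is (i). In the
second case both insertions are admissible. A main vertex carrying one or both of
them has
\[
 \epsilon_v \le \tfrac12 - \sum_{e \ni v} \big(A(c_e) - 1\big).
\]
So it has no edges, and we conclude as before.

It remains to compare the three-point functions in the classes over $b = 0$. The
classical terms agree. For a nonzero contracted class on $Y$, the three
evaluation maps to $\Xb$ coincide and land in $S$. The product of the insertions
has degree $8$, so it vanishes on $S$.
\end{proof}

\section{Explicit formulae for del Pezzo contractions} \label{s:5}

\subsection{Two-component models}

Suppose that $\pi$ contracts one smooth del Pezzo surface $E$ to a point. Suppose
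also that the smoothing has a semistable model, as in
Proposition~\ref{p:models}, with special fiber $Y \cup_E V$. We may take $\Yh =
Y$, and for $\cW^Y$ the degeneration to the normal cone of $E$. Its non-main
component is $T = \PP_E(K_E \oplus \cO)$.

All local vertices then lie on $V$, respectively on $T$. So \eqref{e:cap} becomes
a series of ordinary relative invariants:
\[
 \sV_m = \sum_{g, b} u^{2g - 2 + 2m}
 \big\langle\, \emptyset \mid (1, \pt)^m \big\rangle^{\bullet (V, E)}_{g, b},
 \qquad
 \sW_m = \sum_{g, b} u^{2g - 2 + 2m} q^{b}
 \big\langle\, \emptyset \mid (1, \pt)^m \big\rangle^{\bullet (T, E)}_{g, b} .
\]
Here $(1, \pt)^m$ denotes $m$ ordered transverse contacts at fixed points, and in
$\sW_m$ the class $b$ is projected to $E \subset Y$.

If $K_E^2 \ge 2$, the curves in $E$ with $E.\delta = -1$ are the finitely many
lines of $E$. They miss a general point, so they do not contribute to $\tilde
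\sW_1$. Then \eqref{e:kappa} gives $\kappa(1) = \sV_1$. The constant term of
$\sV_1$ counts the rational curves of $E$-degree one on $V$ through a general
point of $E$.

\subsection{A check on the quintic}

Let $\Xb = \{x_0^2 f_3 + x_0 f_4 + f_5 = 0\} \subset \PP^4$, where the $f_d$ are
general forms of degree $d$ in $x_1, \ldots, x_4$. Blowing up the triple point
gives $Y$, and $E$ is the cubic surface $\{f_3 = 0\}$. The smoothing $X$ is a
quintic. A base change $t = s^3$ followed by one blow-up gives a two-component
model with $V = \{f_3 + s^3 = 0\}$.

Six lines of $V$ pass through a general point of $E$, three over each asymptotic
direction of $E$. So $\kappa(1) = 6 + O(u^2)$.

Let $H$ be the hyperplane class, and let $N_{d, m}$ be the genus zero invariant
of $Y$ with $H.\beta = d$ and $E.\beta = m$. As $H - E$ is nef, only $m \le d$
occurs. In genus zero and degree one, Theorem~\ref{t:weights} predicts
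\begin{equation} \label{e:check}
 2875 = N_{1, 0} + 6 N_{1, 1}.
\end{equation}

We compute the right side independently. The threefold $Y$ has class $5H - 3E$ in
the blow-up of $\PP^4$ at a point, so Givental's mirror theorem \cite{Gi}
applies. Let $q_1, q_2$ correspond to the classes $(d, m) = (0, -1)$ and $(1,
1)$. Modulo $E$, and with $z = 1$, the coefficients of $q_1$, $q_2$ and $q_1 q_2$
in the $I$-function are
\[
 0, \qquad 2 + 13H + 12H^2 + \cdots, \qquad 120 + 770H + 575H^2 + \cdots .
\]
Pairing the quadratic part of $\log I$ with $H$ gives $60 q_2 + 2875 q_1 q_2 +
\cdots$. The coefficient of $q_1$ in $I$ has linear part $6E$, so the mirror map
is $Q_2 = q_2(1 + 6q_1 + \cdots)$. Therefore
\[
 N_{1, 1} = 60, \qquad N_{1, 0} = 2875 - 360 = 2515,
\]
in agreement with \eqref{e:check}. The $60$ curves are the lines $f_3 = f_4 = f_5
= 0$ through the triple point.

\end{document}
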